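\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}{\noindent\textbf{Proof.} }{\hfill$\blacksquare$\bigskip}

\newcommand{\items}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A quarter of the anyprice share for many agents with subadditive valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study how to divide $m$ indivisible goods among $n$ agents with subadditive valuations. We prove that if entitlements are equal and $n$ exceeds an absolute constant, then some allocation gives every agent $\frac14$ of her anyprice share (APS), and hence $\frac14$ of her maximin share (MMS). The best previous ratio was $\Omega(1/\log^* n)$, for the MMS. It follows that for each large $n$ the optimal ratio for the APS is one of $\frac12$, $\frac13$ and $\frac14$.

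We also treat unequal entitlements that are all at most $(\ln n)^{-8}$. In that case, for large $n$, every agent can get a third of the APS that corresponds to $\frac45$ of her entitlement. Finally, for every $n$, the APS of a subadditive valuation is at most four times its MMS.

The proofs use a new allocation process, in which agents defend bundles by making fair gambles.
\end{abstract}

\section{Introduction}

A set $\items$ of $m$ indivisible goods is to be divided among $n$ agents. Agent $i$ has a valuation $v_i$ and an entitlement $b_i>0$, where $\sum_i b_i=1$. An allocation is $\rho$-APS if every agent values her bundle at no less than $\rho$ times her anyprice share, and $\rho$-MMS is defined in the same way for the maximin share. We ask how large $\rho$ can be when valuations are only assumed to be subadditive.

Feige and Grinberg~\cite{FG25} proved that $(1-o(1))\frac{\log\log m}{\log m}$-APS allocations exist. For the smaller class of XOS valuations they obtained the ratio $\frac16$, and $\frac4{17}$ if entitlements are equal. They pointed out that $\frac12$ is an upper bound, and that no known example excludes the ratio $\frac12$ for all subadditive valuations.

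Later work concerned equal entitlements and the MMS. The ratio for subadditive valuations was raised to $\Omega(1/\log\log n)$~\cite{SS25,Feige25}, and recently to $\Omega(1/\log^* n)$ by Li and Sun~\cite{LS26}. These ratios tend to zero as the number of agents grows.

We show that for large $n$ the upper bound of $\frac12$ is within a factor of two of the truth: $\frac14$-APS allocations exist. This is more than the ratio proved in~\cite{FG25} for XOS valuations.

\subsection{Classes of valuation functions}

A valuation is a function $v:2^{\items}\to\mathbb{R}$ with $v(\emptyset)=0$ and $v(S)\le v(T)$ whenever $S\subseteq T$. It is {\em subadditive} if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. It is {\em XOS} if it is a pointwise maximum of additive valuations. Every XOS valuation is subadditive. All our results hold for general subadditive valuations.

\subsection{Share based fairness notions}

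\begin{definition}[\cite{Budish11}]
The maximin share $MMS(\items,v,\frac1n)$ is the largest $z$ such that $\items$ can be partitioned into $n$ bundles, each of value at least $z$.
\end{definition}

\begin{definition}[\cite{BEF21}]
The anyprice share $APS(\items,v,b)$ is the largest $z$ for which there is a random bundle that always has value at least $z$, and contains each item with probability at most $b$.
\end{definition}

A uniformly random part of a partition is such a random bundle. Hence $APS(\items,v,\frac1n)\ge MMS(\items,v,\frac1n)$.

\subsection{Our results}

\begin{theorem}
\label{thm:main}
There is an absolute constant $n_0$ such that every instance with $n\ge n_0$ agents, equal entitlements and subadditive valuations has an allocation in which every agent $i$ gets value at least $\frac14APS(\items,v_i,\frac1n)$.
\end{theorem}

There is no restriction on the number of items or on their values. Using the bound of~\cite{LS26} when $n<n_0$, one gets a constant fraction of the MMS for all $n$.

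Only two ratios above $\frac14$ remain possible, because of the next observation.

\begin{proposition}
\label{pro:integer}
Let $n$ and $k$ be positive integers, and consider instances with $n$ agents, equal entitlements and subadditive valuations. If all of them have $\rho$-APS allocations for some $\rho>\frac1{k+1}$, then all of them have $\frac1k$-APS allocations. Consequently, for every sufficiently large $n$ the optimal ratio is $\frac12$, $\frac13$ or $\frac14$.
\end{proposition}

Our method also applies to unequal entitlements, as long as none is large.

\begin{theorem}
\label{thm:unequal}
For every $0<\alpha<\frac12$ and all sufficiently large $n$, every instance with $n$ agents, subadditive valuations and entitlements $b_i\le(\ln n)^{-8}$ has each of the following.
\begin{enumerate}
\item An allocation giving every agent $i$ at least $\frac12APS(\items,v_i,\alpha b_i)$.
\item An allocation giving every agent $i$ at least $\frac13APS(\items,v_i,\frac45b_i)$.
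\item An allocation giving at least $\frac14APS(\items,v_i,b_i)$ to every agent $i$ who values each single item at less than this amount.
\end{enumerate}
\end{theorem}

For XOS valuations, item~1 with $\alpha=\frac12$ is the tool behind the $\frac4{17}$ bound of~\cite{FG25}. So for small entitlements, this tool extends to all subadditive valuations with an arbitrarily small loss in the entitlement.

The next bound holds for every $n$. It improves on the factors in~\cite{FG25}, which are $5$ for subadditive valuations and $\frac{17}4$ for XOS valuations.

\begin{proposition}
\label{pro:gap}
Every subadditive $v$ satisfies $APS(\items,v,\frac1n)\le4\,MMS(\items,v,\frac1n)$.
\end{proposition}

We do not settle whether the ratio $\frac12$ is attainable. The constant $n_0$ that comes out of our proof is very large, and the proof does not give an efficient algorithm.

\paragraph{Outline of the proof.}
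Suppose that a bundle is worth three times an agent's target. Whenever it is covered by three sets, one of them meets the target. The agent places a {\em claim} on a random such bundle. She then competes for its items in a symmetric contest with three sides. One side summarizes the claims of the other agents. The other two are imaginary, and she controls them. The state of each side is a vector that evolves by fair gambles. A strategy stealing argument shows that with probability about $\frac13$ she can keep a good enough part of the bundle {\em forever}, however the real side adapts to her moves (Section~\ref{sec:claims}).

An agent whose claim fails places a new one, so we expect about three claims per agent. The contests yield disjoint bundles provided that the expected number of claims on each item is below $2.45$. Lowering the target from a third to a quarter of the APS lets us thin the bundles by a factor of $\frac45$, and $3\cdot\frac45<2.45$.

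The main remaining difficulty is that agents who need a new claim are not typical. The state that defeated one claim of an agent might be bad for all her bundles. We prevent this by giving claims small head starts, which are chosen by a price equilibrium (Section~\ref{sec:small}). Items that meet an agent's target on their own are handled in Section~\ref{sec:equal}.

\subsection{Related work}

Ghodsi et al.~\cite{GHSSY22} began the study of the MMS for XOS and subadditive valuations. They proved the ratios $\frac15$ and $\Omega(1/\log m)$ respectively, and the upper bound of $\frac12$. For XOS valuations, Li and Sun~\cite{LS26} obtain $\frac5{16}$-MMS. For subadditive valuations, $\frac12$-MMS allocations exist when there are at most four agents~\cite{CCMS25}. The bounds of~\cite{SS25,Feige25,LS26} come from serving the agents in layers, each with its own copy of the items, and then removing the overlaps. The loss grows with the number of layers. We use a single copy of the items, and let old claims respond to new ones.

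Several ideas in our proof have earlier sources.

\begin{itemize}
\item Comparing the real competition with an imaginary copy of it is a standard way to exploit subadditivity. It appears in Feige's rounding of the configuration LP by a guiding graph~\cite{Feige09}, in the analysis of simultaneous auctions~\cite{FFGL13}, and in the prophet inequality of Correa and Cristi~\cite{CC23}. Such arguments give guarantees in expectation, or to each agent with constant probability. Our task is to satisfy all agents at once.

\item Playing copies of one strategy against each other is classical. Our use of it was suggested by the picking game in~\cite{Feige25} and by the determinacy method of Marks~\cite{Marks16}. The link between separately concave functions and martingales that move one component at a time is due to Aumann and Hart~\cite{AH86}.

\item Our rule for assigning items imitates the peeling of a sparse hypergraph. The number $2.45$ is slightly below the average degree at which a random 3-uniform hypergraph acquires a 2-core~\cite{Molloy05}.
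\end{itemize}

\section{Preliminaries}

In each proof every agent has a target value. Agents with target $0$ need no items, and we scale the other valuations so that the target is $1$. A set is {\em acceptable} to an agent if its value is at least $1$. An item is {\em large} for her if it is acceptable on its own. It suffices to find disjoint acceptable sets, as leftover items can be handed out arbitrarily.

\subsection{Robust bundles}

\begin{definition}
A bundle is {\em $t$-robust} for an agent if it is not the union of $t$ sets that are unacceptable to her. A {\em $(t,\beta)$-supply} for the agent is a distribution over $t$-robust bundles under which each item appears with probability at most $\beta$.
\end{definition}

By subadditivity, a bundle of value at least $t$ is $t$-robust. So an agent with $APS(\items,v,b)\ge t$ has a $(t,b)$-supply. Deleting an unacceptable set (possibly empty) from a $(t+1)$-robust bundle leaves a $t$-robust bundle.

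\begin{lemma}
\label{lem:thin}
If an agent has a $(4,\beta)$-supply whose bundles contain no large item, then she has a $(3,\frac45\beta)$-supply that consists of subsets of these bundles.
\end{lemma}

\begin{proof}
Let $B$ be a bundle of the supply. It suffices to find a random 3-robust subset of $B$ that contains each item with probability at most $\frac45$. By the minimax theorem for finite games, it suffices to show that for all nonnegative prices on $B$ that sum to $1$, some 3-robust subset costs at most $\frac45$.

If an unacceptable $S\subseteq B$ costs at least $\frac15$, take $B\setminus S$. Otherwise every unacceptable subset of $B$, and in particular every item, costs less than $\frac15$. Collect items until their price first reaches $\frac35$. The resulting set costs less than $\frac45$, and it is too expensive to be a union of three unacceptable sets.
\end{proof}

\subsection{Standard tools}

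Inequalities between vectors, and products, exponentials, logarithms and positive parts of vectors, are taken coordinatewise. A dot denotes the inner product. All our random processes have a bounded number of steps, each with finitely many outcomes. We use three standard theorems.

\begin{itemize}
\item {\em The minimax theorem}~\cite{Fan53}. Let $X\subset\mathbb{R}^d$ be compact and convex, and let $Y$ be a convex set. If $F(x,y)$ is convex and continuous in $x$ and concave in $y$, then $\min_x\sup_yF=\sup_y\min_xF$.

\item {\em Kakutani's theorem}~\cite{Kakutani41}. A correspondence from a nonempty compact convex subset of $\mathbb{R}^d$ to itself has a fixed point if its values are nonempty and convex and its graph is closed.

\item {\em Ville's inequality.} A nonnegative supermartingale that starts at $Z_0$ ever reaches $z>0$ with probability at most $Z_0/z$.
\end{itemize}

\section{Claims and gambles}
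\label{sec:claims}

\subsection{Claims}

Fix a positive integer $R$, the number of {\em levels}. For $B\subseteq\items$ let $K_B=[0,1]^{B\times\{1,\ldots,R\}}$, and let $K=K_{\items}$. When needed, we restrict vectors of $K$ to $B$, and extend vectors of $K_B$ by zeros. The {\em height} $h_x(e)$ of item $e$ in a vector $x$ is the largest $h\in\{0,\ldots,R\}$ such that $x(e,1)=\cdots=x(e,h)=1$. Informally, $x(e,r)$ is the probability that $e$ will eventually be blocked at level $r$.

\begin{definition}
\label{def:claim}
A {\em claim of order $t\ge2$} consists of an agent, a bundle $B$, and a tuple $\mathbf{y}=(y^1,\ldots,y^{t-1})$ of vectors in $K_B$, called {\em shadows}. By convention, $y^j(e,0)=1$ for $e\in B$. The claim has a {\em rank} $\kappa(e)$ for each $e\in B$, and a {\em pressure} $u\in K_B$. There are two kinds of claims.
\begin{itemize}
\item In a {\em plain} claim, $B$ is $t$-robust, and
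$$\kappa(e)=\min_jh_{y^j}(e),\qquad u(e,r)=\prod_jy^j(e,r-1).$$
\item In a {\em cautious} claim, $B$ is 2-robust, and
$$\kappa(e)=\max_jh_{y^j}(e),\qquad u(e,r)=1-\prod_j\bigl(1-y^j(e,r-1)\bigr).$$
\end{itemize}
Against a vector $x$, the claim {\em holds} the items $e\in B$ with $h_x(e)\le\kappa(e)$. It {\em wins} if the set of items that it holds is acceptable to its agent.
\end{definition}

Cautious claims will be used only in Section~\ref{sec:equal}.

At every moment our processes have a set of {\em live} claims, and a nonnegative vector $f$, the {\em forecast}, which accounts for claims that are yet to be opened. The {\em total pressure} $x\in K$ and the {\em opposition} $x_a\in K$ to a live claim $a$ are
\begin{equation}
\label{eq:x}
x=1-\exp(-f)\prod_{a'}(1-u_{a'}),\qquad x_a=1-\exp(-f)\prod_{a'\ne a}(1-u_{a'}),
\end{equation}
where the products range over live claims. Holding and winning by a live claim always refer to its opposition.

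\begin{lemma}
\label{lem:disjoint}
If $x(e,R)<1$, then at most one live claim holds item $e$.
\end{lemma}

\begin{proof}
Suppose that $a$ and $a'$ both hold $e$, with $\kappa_a(e)\le\kappa_{a'}(e)$. For both kinds of claims, $u_{a'}(e,r)=1$ for all $r\le\min[R,\kappa_{a'}(e)+1]$. As $x(e,R)<1$, we must have $\kappa_{a'}(e)+1<R$. Then $h_{x_a}(e)\ge\kappa_{a'}(e)+1>\kappa_a(e)$, so $a$ does not hold $e$.
\end{proof}

\subsection{The gambling game}

A {\em fair step} replaces one shadow by a finitely supported random vector in $K_B$ whose expectation is that shadow. A {\em gamble} is a sequence of boundedly many fair steps (possibly none), each chosen after seeing the outcomes of the earlier ones. Gambles have two useful properties.

\begin{itemize}
\item They preserve the expected pressure, because the pressure is affine in each shadow.
\item They never lower a height, because a fair step cannot change a coordinate that equals $1$.
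\end{itemize}

Fix the agent, bundle, order and kind of a claim. Let $I(x;\mathbf{y})$ be $1$ if shadows $\mathbf{y}$ win against $x$, and $0$ otherwise. Let $s=1$ for a plain claim, and $s=t-1$ for a cautious claim. The next lemma is the core of the paper. One may think of $W_k$ as the probability of surviving $k$ more moves by the opposition.

\begin{lemma}
\label{lem:game}
There are functions $W_k:K_B\times K_B^{t-1}\to[0,1]$, for $k\ge0$, with the following properties.
\begin{enumerate}
\item $W_k(x;\mathbf{y})$ is convex and non-increasing in $x$.
\item For all $k\ge1$, $x$, $\mathbf{y}$ and $\xi>0$, there is a gamble from $\mathbf{y}$ whose outcome $\mathbf{Y}$ satisfies
$$\E\bigl[I(x;\mathbf{Y})\,W_{k-1}(x;\mathbf{Y})\bigr]\ge W_k(x;\mathbf{y})-\xi.$$
\item $W_k(x;x,\ldots,x)\ge\frac st$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $V_0\equiv1$, and define recursively
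$$W_k(x;\mathbf{y})=\inf_X\E\bigl[V_k(X;\mathbf{y})\bigr],\qquad
V_{k+1}(x;\mathbf{y})=\sup_{\mathbf{Y}}\E\bigl[I(x;\mathbf{Y})\,W_k(x;\mathbf{Y})\bigr].$$
Here $X$ ranges over finitely supported random vectors in $K_B$ with expectation $x$, and $\mathbf{Y}$ ranges over outcomes of gambles from $\mathbf{y}$. So $W_k$ is the largest function below $V_k$ that is convex in $x$. Property~2 follows from $W_k\le V_k$.

Monotonicity is proved by induction. Suppose that $V_k$ is non-increasing in $x$, and let $x\le x'$. Given $X$ with expectation $x$, let $X'=X+(1-X)\frac{x'-x}{1-x}$, coordinatewise and with $\frac00=0$. Then $X'\in K_B$, $X'\ge X$ and $\E[X']=x'$. Hence $W_k$ is non-increasing in $x$. So is $I$, and therefore so is $V_{k+1}$. This proves property~1.

Each $V_k$ is concave in every single shadow, because a gamble may begin with any fair step. The same holds for $W_k$, which is an infimum of averages of such functions. A gamble therefore cannot raise the expectation of $W_k$, and so $V_{k+1}\le W_k$.

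For a tuple $\mathbf{z}=(z_1,\ldots,z_t)\in K_B^t$, let $\mathbf{z}^{(j)}=(z_j;z_{j+1},\ldots,z_{j-1})$ be its $j$th cyclic shift. We have $I(\mathbf{z}^{(j)})=1$ for at least $s$ indices $j$. Indeed, for a plain claim the $t$ held sets cover $B$, because $e$ is held in shift $j$ if $z_j$ gives it minimum height. As $B$ is $t$-robust, one of these sets is acceptable. For a cautious claim, each item is missing from at most one held set. Any two of the sets cover $B$, so at most one is unacceptable.

We now show by induction on $k_1+\cdots+k_t$ that
\begin{equation}
\label{eq:steal}
\sum_{j=1}^tV_{k_j}(\mathbf{z}^{(j)})\ge s\qquad\text{for all }\mathbf{z}\in K_B^t.
\end{equation}
This is clear if at least $s$ of the $k_j$ are $0$. Otherwise, given $\mathbf{z}$, there is $j$ with $k_j\ge1$ and $I(\mathbf{z}^{(j)})=1$. Let $z_j$ vary while the other components stay fixed, and consider
$$G(z_j)=s-\sum_{l\ne j}V_{k_l}(\mathbf{z}^{(l)}).$$
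The function $G$ is convex, because $z_j$ is a shadow in each term of the sum. By the induction hypothesis, $G(z_j)\le V_{k_j-1}(\mathbf{z}^{(j)})$ for all $z_j$. Being convex, $G$ also satisfies $G(z_j)\le W_{k_j-1}(\mathbf{z}^{(j)})$. At the given tuple, the empty gamble shows that $W_{k_j-1}(\mathbf{z}^{(j)})\le V_{k_j}(\mathbf{z}^{(j)})$. This proves~(\ref{eq:steal}).

Taking all $k_j=k+1$ and all $z_j=x$ gives $W_k(x;x,\ldots,x)\ge V_{k+1}(x;x,\ldots,x)\ge\frac st$.
\end{proof}

\subsection{Responses}

Fix $\xi>0$. Each claim carries a {\em counter} $k$, which starts at $H=tmR$. It also has a {\em size} $\sigma\ge0$, which is an affine function of its pressure, fixed when the claim is opened. A claim that is opened with $\sigma>1$ dies at once. The pressure of a dead claim is taken to be $0$.

A live claim $a$ that does not win may {\em respond}. It makes the gamble of Lemma~\ref{lem:game}(2), for its counter $k$, its opposition $x_a$, and error $\xi/H$. If it now wins and $\sigma\le1$, it stays live and its counter drops by one. Otherwise it dies. The whole response counts as one step of the process.

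A response that the claim survives must raise a height in one of its shadows. This can happen at most $(t-1)mR$ times. So a claim responds at most $H$ times, and its counter stays positive.

A response does not increase the expected pressure of the responding claim. By~(\ref{eq:x}), it does not increase the expected total pressure, or the expected opposition to any other claim.

\begin{lemma}
\label{lem:survive}
Suppose that while claim $a$ is live, each step of the process is either a response by $a$, or leaves $a$ unchanged and does not increase any coordinate of $x_a$ in conditional expectation. If $a$ starts with opposition $x_a$, shadows $\mathbf{y}$ and size $\sigma$, then the conditional probability that it is live when the process stops is at least
$$W_H(x_a;\mathbf{y})-\sigma-\xi.$$
\end{lemma}

\begin{proof}
The bound is negative if $\sigma>1$, so assume that $a$ starts live. Let $\phi=W_k(x_a;\mathbf{y})-\sigma-\xi k/H$, evaluated at the current state, while $a$ is live. Let $\phi=0$ once it is dead. We show that $\phi$ is a submartingale.

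For steps other than responses by $a$, this follows from Lemma~\ref{lem:game}(1) and Jensen's inequality. After a response by $a$ whose gamble has outcome $\mathbf{Y}$, the new value of $\phi$ is at least
$$I(x_a;\mathbf{Y})\,W_{k-1}(x_a;\mathbf{Y})-\sigma(\mathbf{Y})-\xi(k-1)/H.$$
Indeed, equality holds if $a$ survives, and the expression is at most $0$ if $a$ dies. The gamble preserves the expected size. So the expectation of this expression is at least the old value of $\phi$.

The lemma follows because at the end $\phi\le1$ if $a$ is live, and $\phi=0$ otherwise.
\end{proof}

\section{Small entitlements}
\label{sec:small}

In this section we prove the following theorem.

\begin{theorem}
\label{thm:supply}
Let $t=3$ and $\beta=\frac45$, or let $t=2$ and $0<\beta<\frac12$. For all sufficiently large $n$ the following holds. Suppose that there are at most $n$ agents, and that each agent $i$ has a $(t,\beta_i)$-supply, where $\sum_i\beta_i\le\beta$ and $\beta_i\le(\ln n)^{-8}$. Then some allocation gives every agent an acceptable bundle.
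\end{theorem}

Theorem~\ref{thm:unequal} is a direct consequence. For item~1 take $t=2$ and $\beta_i=\alpha b_i$. For item~2 take $t=3$ and $\beta_i=\frac45b_i$. For item~3 keep only the agents with no large item, and apply Lemma~\ref{lem:thin} to their $(4,b_i)$-supplies.

\subsection{Parameters}
\label{sec:parameters}

Let $\Lambda=\frac{49}{20}$ if $t=3$, and $\Lambda=\beta+\frac12$ if $t=2$. In both cases $t\beta<\Lambda<3$.

\begin{lemma}
\label{lem:eta}
There is a constant $0<\eta\le\frac14$ such that
\begin{align*}
1-\exp(-\Lambda z^{t-1})&\le(1-2\eta)z&&\text{for }0\le z\le1,\\
\Lambda z^{t-1}&\le(1-2\eta)z&&\text{for }0\le z\le\tfrac13.
\end{align*}
\end{lemma}

\begin{proof}
For $t=2$ both inequalities follow from $\Lambda<1$. For $t=3$ the second follows from $\Lambda<3$. For the first, consider $-\ln(1-z)-\Lambda z^2$ on $[0,1)$. It starts at $0$, increases up to $z=\frac27$, decreases up to $z=\frac57$, and then increases. Its value at $\frac57$ is $\ln\frac72-\frac54>0$. Hence $(1-\exp(-\Lambda z^2))/z<1$ on $(0,1]$. This ratio is continuous and tends to $0$ as $z\to0$, so its supremum is less than $1$.
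\end{proof}

Let $q_r=(1-\eta)^r$ for $r\ge0$, and let $q\in K$ be the vector with $q(e,r)=q_r$. Fix a constant $\epsilon>0$ so small that $p=\frac1t-4\epsilon$ satisfies $p\ge\frac14$ and $\beta/p<\Lambda$. Set
$$L=\ln n,\qquad\Omega=L^2,\qquad\delta=L^{-5},\qquad\beta^*=L^{-8},\qquad\xi=\epsilon,$$
and choose $R$ so that $mq_R\le\frac1n$. All $o(1)$ terms refer to $n\to\infty$, and are uniform in $m$ and $R$.

All claims in this section are plain and of order $t$. We write $W^{i,B}(x;y)$ for $W_H(x;y,\ldots,y)$, where $W_H$ is the function of Lemma~\ref{lem:game} for agent $i$ and bundle $B$.

\subsection{How to open a claim}

An {\em opening} for agent $i$ is a finitely supported distribution over pairs $(B,y)$, where $B$ is distributed according to her supply and $y\in K_B$. The new claim will have bundle $B$, and all its shadows will start at $y$. The expected {\em head start} of the opening is the vector $d_i=\E[(y-q)^+]\in K$.

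The next lemma gives openings whose head starts are small in total. It also bounds the chance of a new claim from below by a linear function of its opposition. The slopes of these functions are bounded by one vector $\omega$, common to all agents. This is what will make the functions concentrated.

\begin{lemma}
\label{lem:open}
There are a vector $\omega$, and for every agent $i$ an opening and a vector $g_i$ with $0\le g_i\le\omega$, such that:
\begin{enumerate}
\item $\omega\cdot q=\Omega$, and $\omega(e,r+1)\le2\omega(e,r)$ for all $e$ and $1\le r<R$.
\item $\E[W^{i,B}(x;y)]\ge\frac1t-\epsilon-g_i\cdot(x-q)$ for all $i$ and all $x\in K$.
\item $\omega\cdot d_i\le2\beta_i$ for all $i$, and $\sum_id_i\le\frac4\Omega q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta=\epsilon/3$.

{\bf One bundle.} Fix $i$, $B$ and a nonnegative price vector $\tau$, and work in $K_B$. The set $K'=(1-\zeta)K_B+\zeta q$ is compact and convex. It contains $q$ and lies in the interior of $K_B$, where convex functions are continuous. For $x\in K'$ and a finitely supported distribution $\mu$ on $K'$, let
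$$F(x,\mu)=\E_{y\sim\mu}\bigl[W^{i,B}(x;y)+\tau\cdot(x-q)^+-\tau\cdot(y-q)^+\bigr].$$
If $\mu$ is the point mass at $x$, then $F(x,\mu)\ge\frac1t$ by Lemma~\ref{lem:game}(3). By the minimax theorem, a single $\mu$ satisfies $F(x,\mu)\ge\frac1t-\zeta$ for all $x\in K'$. Taking $x=q$ gives
\begin{equation}
\label{eq:cost}
\tau\cdot\E_\mu[(y-q)^+]\le1.
\end{equation}
Let $G(x)=\E_\mu[W^{i,B}(x;y)]$. For $x\in K_B$, the point $x'=(1-\zeta)x+\zeta q\in K'$ satisfies $(x'-q)^+\le(x-q)^+$, and by convexity $G(x')\le G(x)+\zeta$. Hence
$$\max_{0\le g\le\tau}\bigl[G(x)+g\cdot(x-q)\bigr]=G(x)+\tau\cdot(x-q)^+\ge\tfrac1t-2\zeta.$$
We use the minimax theorem again, now with $g$ in the compact set. It gives a single $g$, supported on the coordinates of $B$ and with $0\le g\le\tau$, such that
\begin{equation}
\label{eq:linear}
G(x)\ge\tfrac1t-2\zeta-g\cdot(x-q)\qquad\text{for all }x\in K_B.
\end{equation}

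{\bf One agent.} Let $S_i$ be the set of pairs $(g,d)$ for which some opening of agent $i$ has expected head start $d$, and satisfies $\E[W^{i,B}(x;y)]\ge\frac1t-2\zeta-g\cdot(x-q)$ for all $x\in K$. Openings can be mixed, so $S_i$ is convex, and so is its closure $\bar S_i$. For $\omega\ge0$ define
$$D_i(\omega)=\bigl\{d\in K:\ \omega\cdot d\le\beta_i,\text{ and }(g,d)\in\bar S_i\text{ for some }0\le g\le\omega\bigr\}.$$
This set is nonempty. To see this, take $\tau=\omega/\beta_i$, and average~(\ref{eq:cost}) and~(\ref{eq:linear}) over the supply. Each item is in $B$ with probability at most $\beta_i$, so the average of the vectors $g$ is at most $\beta_i\tau=\omega$. The correspondence $D_i$ has convex values and a closed graph.

{\bf All agents.} Let $\mathcal{P}$ be the set of nonnegative vectors that satisfy property~1. It is nonempty, compact and convex. Map a point $(\omega,(d_i)_i)\in\mathcal{P}\times\prod_iK$ to the set of all $(\omega',(d'_i)_i)$ such that $\omega'$ maximizes $\omega'\cdot\sum_id_i$ over $\mathcal{P}$, and $d'_i\in D_i(\omega)$ for all $i$. By Kakutani's theorem there is a fixed point. At this point every $\omega'\in\mathcal{P}$ satisfies
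$$\omega'\cdot\sum_id_i\le\omega\cdot\sum_id_i\le\sum_i\beta_i\le1.$$
Given a coordinate $(e,r)$, let $\omega'(e,r-j)=A2^{-j}$ for $0\le j<r$, and let $\omega'$ be $0$ elsewhere. Choose $A$ so that $\omega'\in\mathcal{P}$. As $2(1-\eta)\ge\frac32$, we have $\Omega=\omega'\cdot q\le3Aq_r$. Therefore $\sum_id_i(e,r)\le\frac1A\le\frac3\Omega q_r$.

Finally, choose $0\le g_i\le\omega$ with $(g_i,d_i)\in\bar S_i$, and use an opening whose pair in $S_i$ is sufficiently close to $(g_i,d_i)$. The slack in properties~2 and~3 absorbs the difference.
\end{proof}

We fix these openings from now on. Taking $x=0$ in property~2 gives $g_i\cdot q\le1$.

Let $\bar u_i$ be the expected pressure of a claim drawn from the opening of agent $i$, before its size is checked. Clearly $\bar u_i\le\beta_i$ in every coordinate. As $t\le3$, we have $z^{t-1}\le w^{t-1}+2(z-w)^+$ for $z,w\in[0,1]$. So with the convention $d_i(e,0)=0$,
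\begin{equation}
\label{eq:ubar}
\bar u_i(e,r)\le\beta_iq_{r-1}^{t-1}+2d_i(e,r-1).
\end{equation}
Put $f_i=-\ln(1-\bar u_i)$. Then $\bar u_i\le f_i\le\bar u_i/(1-\beta^*)$.

Call level $r$, and the coordinates at that level, {\em low} if $q_{r-1}>\frac13$, and {\em high} otherwise. Low levels have $q_r\ge\frac14$. Let $\lambda(B)$ be the sum of $\omega$ over the low coordinates of the items of $B$. We define the size of a claim by
$$\sigma=\frac1\delta\Bigl(\lambda(B)+\sum_{c\text{ high}}\omega(c)u(c)\Bigr).$$
By~(\ref{eq:ubar}) and Lemma~\ref{lem:open}, a new claim of agent $i$ has
\begin{equation}
\label{eq:size}
\E[\sigma]\le\frac{4\beta_i\,(\omega\cdot q)+4\,(\omega\cdot d_i)}\delta\le\frac{12\beta_i\Omega}\delta\le\frac{12}L\le\epsilon.
\end{equation}

\subsection{The allocation process}

The {\em weight} of a claim of agent $i$ is $\beta_i$. At the start there are no claims, and the forecast is $f^0(e,r)=\Lambda q_{r-1}^{t-1}+\eta q_{r-1}$.

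\begin{enumerate}
\item As long as some live claim does not win, let such a claim respond.
\item If every agent has a live claim, stop, and give each agent the items that her claim holds.
\item Otherwise choose an agent $i$ with no live claim. Abort in each of the following cases.
\begin{enumerate}
\item The total pressure satisfies $g_i\cdot(x-q)>\epsilon$.
\item Agent $i$ has already opened $\lceil4L\rceil$ claims.
\item Another claim of agent $i$ would bring the total weight of all claims ever opened above $(1-\beta^*)\Lambda$.
\end{enumerate}
\item In one step, subtract $f_i$ from the forecast and open a claim drawn from the opening of agent $i$. Return to~1.
\end{enumerate}

The process has boundedly many steps, and an agent never has two live claims.

The forecast stays nonnegative. By~(\ref{eq:ubar}) and rules (b) and (c), the total amount subtracted from $f(e,r)$ is at most
$$\Lambda q_{r-1}^{t-1}+\frac{2\lceil4L\rceil}{1-\beta^*}\cdot\frac4\Omega\,q_{r-1},$$
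and this is at most $f^0(e,r)$ for large $n$.

Step~4 multiplies $1-x$, and $1-x_a$ for every older claim $a$, by $\exp(f_i)(1-u)$, where $u$ is the pressure of the new claim. This factor has expectation at least $1$. Thus every coordinate of $x$ is a supermartingale, and Lemma~\ref{lem:survive} applies to every claim. By Lemma~\ref{lem:eta}, at the start we have
\begin{equation}
\label{eq:start}
x\le q\text{ on all coordinates},\qquad f^0\le q\text{ on high coordinates}.
\end{equation}

\begin{lemma}
\label{lem:concentration}
With probability $1-o(1)$, the inequality $g_i\cdot(x-q)\le\epsilon$ holds for all agents $i$ at all times.
\end{lemma}

The reason is that live claims have size at most $1$, so no single claim has much influence on $g_i\cdot x$. The details are in Appendix~\ref{sec:concentration}. We now prove Theorem~\ref{thm:supply}.

\medskip

\begin{proof}
Condition on the history up to an execution of step~4 for agent $i$. The initial opposition to the new claim is determined by this history, and is at most the current total pressure $x$. By Lemma~\ref{lem:survive}, Lemma~\ref{lem:open}(2), inequality~(\ref{eq:size}) and rule~(a), the claim is live at the end with probability at least
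$$\tfrac1t-\epsilon-g_i\cdot(x-q)-\E[\sigma]-\xi\ge\tfrac1t-4\epsilon=p.$$

We bound the probability of each way in which the process can fail.

\begin{itemize}
\item By Lemma~\ref{lem:concentration}, rule (a) applies with probability $o(1)$.

\item An agent opens a claim only after her previous one has died. So the probability that she opens $j$ claims and all of them die is at most $(1-p)^j$. Rule (b) therefore applies with probability at most $n(\frac34)^{4L}=o(1)$.

\item Let $Y$ be the total weight of all claims ever opened. The expected weight of the claims that are live at the end is at least $p\,\E[Y]$. This weight never exceeds $\beta$, so $\E[Y]\le\beta/p$. Rule (c) applies only if $Y>(1-\beta^*)\Lambda-\beta^*$. By Markov's inequality, this has probability at most $\frac\beta{p\Lambda}+o(1)$.

\item By~(\ref{eq:start}) and Ville's inequality, the probability that $x(e,R)$ reaches $1$ for some item $e$ is at most $mq_R\le\frac1n$.
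\end{itemize}

As $\frac\beta{p\Lambda}$ is a constant smaller than $1$, for large $n$ there is a run in which none of these events occurs. That run stops in step~2, and every agent has a winning claim. By Lemma~\ref{lem:disjoint}, the held sets are disjoint.
\end{proof}

\section{Equal entitlements}
\label{sec:equal}

In this section we prove Theorem~\ref{thm:main}. We start by matching agents to large items. If many agents remain, Theorem~\ref{thm:supply} serves them. If few remain, each of them either has a very good supply, or can trade places with almost any matched agent. The next lemma handles this second case.

\begin{lemma}
\label{lem:few}
For every positive integer $\ell$ there is $\gamma_\ell>0$ with the following property. Suppose that there are $T\le3\ell-2$ {\em candidate} agents, each with a $(3,\frac4{5\ell})$-supply, and at most $\ell$ {\em light} agents, each with a $(2,\gamma_\ell)$-supply. Then some allocation gives acceptable bundles to all light agents and to at least $\lceil T/3\rceil$ candidates.
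\end{lemma}

\begin{proof}
Take $\eta$ and $q$ as in Section~\ref{sec:parameters}, for order $3$ and $\Lambda=\frac{49}{20}$. Let $t'=18\ell^2$ and $\gamma_\ell=\frac\eta{\ell t'}$. Choose $\xi>0$ with $3\ell(\ell+2)\xi<\frac16$, and $R$ with $mq_R\le\xi$.

Every agent independently draws one bundle from her supply. Candidates open plain claims of order $3$, and light agents open cautious claims of order $t'$. All shadows start at $q$. The forecast and all sizes are $0$. Claims then respond until all live claims win. No further claims are opened.

We first show that the initial total pressure has expectation at most $q$. We need the inequality
\begin{equation}
\label{eq:binomial}
(1-z/\ell)^{3\ell-2}\ge\exp(-3z)\qquad\text{for }0\le z\le\tfrac45.
\end{equation}
The function $(3\ell-2)\ln(1-z/\ell)+3z$ is concave and vanishes at $0$, so it suffices to check $z=\frac45$. For $\ell=1$ the inequality then says $\ln5\le\frac{12}5$. For $\ell\ge2$ let $w=\frac4{5\ell}\le\frac25$. Then
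$$-\ln(1-w)\le w+\frac{w^2}{2(1-w)}\le w\Bigl(1+\frac2{3\ell}\Bigr),$$
and $(3\ell-2)(1+\frac2{3\ell})\le3\ell$. This proves~(\ref{eq:binomial}).

At coordinate $(e,r)$, a candidate has expected pressure at most $\frac4{5\ell}q_{r-1}^2$, and a light agent at most $\gamma_\ell t'q_{r-1}$. By independence,~(\ref{eq:binomial}) and Lemma~\ref{lem:eta},
$$\E[x(e,r)]\le1-\exp\bigl(-\tfrac{12}5q_{r-1}^2\bigr)+\eta q_{r-1}\le q_r.$$

The initial opposition to a claim is independent of its own bundle, and it too has expectation at most $q$. We apply Jensen's inequality with Lemmas~\ref{lem:game} and~\ref{lem:survive}. A candidate's claim survives with probability at least $\frac13-\xi$, and a light agent's claim with probability at least $1-\frac1{t'}-\xi$.

Call a run {\em good} if the claims of all light agents survive, and at the end $x(e,R)<1$ for all $e$. In a good run the held sets are disjoint, by Lemma~\ref{lem:disjoint}. A run fails to be good with probability at most $\frac\ell{t'}+(\ell+1)\xi<1$. This settles the case $T=0$.

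If $T\ge1$, let $Y$ be the number of surviving candidates if the run is good, and $0$ otherwise. Then
$$\E[Y]\ge\frac T3-T\Bigl(\frac\ell{t'}+(\ell+2)\xi\Bigr)>\frac{T-1}3\ge\Bigl\lceil\frac T3\Bigr\rceil-1.$$
So some good run has at least $\lceil T/3\rceil$ surviving candidates.
\end{proof}

We now prove Theorem~\ref{thm:main}.

\medskip

\begin{proof}
Choose $n_1$ such that for every $\ell\ge n_1$ we have $\frac4{5\ell}\le(\ln\ell)^{-8}$, and Theorem~\ref{thm:supply} with $t=3$ holds for $n=\ell$. Choose an integer $N$ such that $\frac2N\le\gamma_\ell$ for all $\ell<n_1$. Let $n_0=n_1(N+4)$, and let $n\ge n_0$.

We may assume that every agent has positive APS. (If none does, there is nothing to prove. Otherwise, replace the valuation of each agent whose APS is $0$ by that of an agent whose APS is positive.) Scale the valuations so that every APS is $4$. Then every agent has a $(4,\frac1n)$-supply, and needs an acceptable bundle.

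Take a maximum matching between agents and items that are large for them. Let $P$ be the set of matched items, and let $\ell=n-|P|$ be the number of unmatched agents. We may assume that $\ell\ge1$.

Call an agent {\em confined} if all her large items are in $P$. By maximality, every unmatched agent is confined. The random bundle of a confined agent avoids $P$ with probability at least $\frac\ell n$. Conditioning on this event gives a $(4,\frac1\ell)$-supply with no large items. By Lemma~\ref{lem:thin}, every confined agent has a $(3,\frac4{5\ell})$-supply within $\items\setminus P$.

If $\ell\ge n_1$, Theorem~\ref{thm:supply} serves all unmatched agents from $\items\setminus P$, and we are done. So assume that $\ell<n_1$. For an unmatched agent $i$, let $m_i$ be her number of large items. Call her {\em light} if $n-m_i\ge N$, and {\em heavy} otherwise.

Consider the random bundle $B$ from the $(4,\frac1n)$-supply of a light agent $i$. It contains a large item with probability at most $\frac{m_i}n$. By Markov's inequality, it contains at least two of the other items of $P$ with probability at most $\frac{n-m_i}{2n}$. With probability at least $\frac{n-m_i}{2n}\ge\frac N{2n}$ neither event occurs, and then $B\setminus P$ is 3-robust. Conditioning on this gives her a $(3,\frac2N)$-supply within $\items\setminus P$. In particular, this is a $(2,\gamma_\ell)$-supply.

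If there are no heavy agents, Lemma~\ref{lem:few} with $T=0$ completes the proof. Otherwise let $\ell'\ge1$ be their number. For each heavy agent, fewer than $N$ items of $P$ are not large. Let $J$ be the set of matched agents whose item is large for all heavy agents. Then
$$|J|\ge n-\ell-\ell N\ge3\ell.$$
Every agent in $J$ is confined. Otherwise she could take a large item outside $P$ and pass her own item to a heavy agent, which would enlarge the matching.

Choose $3\ell'-2$ agents of $J$ as candidates. By Lemma~\ref{lem:few}, the items of $\items\setminus P$ suffice to give acceptable bundles to all light agents and to $\ell'$ candidates. These $\ell'$ candidates pass their matched items to the $\ell'$ heavy agents. All other matched agents keep their items. Now every agent has an acceptable bundle.
\end{proof}

\appendix

\section{APS versus MMS, and the possible ratios}

We first prove Proposition~\ref{pro:gap}.

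\medskip

\begin{proof}
We may assume that the APS is $4$, and we need $n$ disjoint acceptable bundles. Each large item is one such bundle. So suppose that there are only $n-\ell$ large items, where $\ell\ge1$. Conditioning on avoiding them and applying Lemma~\ref{lem:thin} gives a $(3,\frac4{5\ell})$-supply on the other items. Lemma~\ref{lem:few}, with $3\ell-2$ candidates who all have valuation $v$, provides the missing $\ell$ bundles.
\end{proof}

Next we prove Proposition~\ref{pro:integer}.

\medskip

\begin{proof}
Suppose that some instance has no $\frac1k$-APS allocation. Let the target of each agent be $\frac1k$ of her APS. For an agent $i$ with a positive target, let $c_i(S)$ be the least number of unacceptable sets that cover $S$, or $\infty$ if there is no such cover. Replace $v_i$ by $v'_i=\min[c_i,k+1]$, which is a subadditive valuation.

The bundles that certify her original APS are $k$-robust, so her new APS is $k+1$. Every allocation gives some agent $i$ a bundle that was unacceptable to her, and that bundle has $v'_i$ value at most $1$. So the new instance has no $\rho$-APS allocation for any $\rho>\frac1{k+1}$.

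The last statement of the proposition follows from Theorem~\ref{thm:main} and the upper bound of $\frac12$. That bound holds for every $n\ge3$, because there are XOS valuations whose APS is twice their MMS~\cite{FG25}.
\end{proof}

\section{Proof of Lemma~\ref{lem:concentration}}
\label{sec:concentration}

Write $g_i=g_i^{\rm hi}+g_i^{\rm lo}$, by splitting into high and low coordinates. We show that with probability $1-o(1)$, both $g_i^{\rm hi}\cdot(x-q)$ and $g_i^{\rm lo}\cdot(x-q)$ are at most $o(1)$, for all agents and at all times. Recall that $0\le g_i\le\omega$ and $g_i\cdot q\le1$. Every live claim has size at most $1$, and so it satisfies
\begin{equation}
\label{eq:cap}
\lambda(B)\le\delta\qquad\text{and}\qquad g_i^{\rm hi}\cdot u\le\delta.
\end{equation}

\paragraph{High levels.}
Fix $i$, write $g=g_i^{\rm hi}$, and let
$$Z=\exp(\Omega\,g\cdot f)\prod_{a\text{ live}}(1+\Omega\,g\cdot u_a).$$
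This is a supermartingale. A response changes one factor of the product, and does not increase its expectation. When agent $j$ opens a claim, the new factor has expectation at most $1+\Omega\,g\cdot\bar u_j\le\exp(\Omega\,g\cdot f_j)$, and this is offset by the change in the forecast.

By~(\ref{eq:start}), initially $\ln Z\le\Omega\,g\cdot q$. By Ville's inequality, with probability at least $1-n^{-2}$ we have $\ln Z\le\Omega\,g\cdot q+2L$ at all times.

For a lower bound on $Z$ we use $\ln(1+z)\ge z(1-z)$ for $z\ge0$, the bound~(\ref{eq:cap}), and $x\le f+\sum_au_a$. These give $\ln Z\ge\Omega(1-\Omega\delta)\,g\cdot x$. Hence
$$g\cdot x\le\frac{g\cdot q+2/L}{1-L^{-3}}\le g\cdot q+o(1).$$
A union bound over the agents completes this part.

\paragraph{Low levels.}
Let $\Delta$ denote the change of a quantity in one step. For each step define
$$D=\sum_{c\text{ low}}\omega(c)\,|\Delta x(c)|,$$
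and let $Q$ be the sum of $D^2$ over all steps. These quantities do not depend on $i$. We show that $D\le2\delta$ always, and that $\E[Q]\le84\,\delta\Omega$.

The sum of $\omega$ over all low coordinates is at most $4\Omega$. So a new claim of agent $j$ has $\E[\lambda(B)]\le4\beta_j\Omega$. Recall also that the total weight of all opened claims is less than $3$.

\begin{itemize}
\item Suppose that agent $j$ opens a claim, with pressure $u$ after its size is checked. Then $|\Delta x|\le f_j+u$, and $f_j\le2\beta_j$ in every coordinate. So $D\le8\beta_j\Omega+\delta\le2\delta$ for large $n$, and the conditional expectation of $D$ is at most $12\beta_j\Omega$. All such steps together contribute at most $2\delta\cdot12\Omega\cdot3=72\,\delta\Omega$ to $\E[Q]$.

\item Suppose that a claim with bundle $B$ and pressure $u$ responds. Then $|\Delta x|\le|\Delta u|$. By~(\ref{eq:cap}) we get $D\le\delta$, and by the Cauchy--Schwarz inequality
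$$D^2\le\delta\sum_{c\text{ low}}\omega(c)\,(\Delta u(c))^2.$$
Only coordinates of $B$ contribute to this sum. From the opening of the claim onward, each $z=u(c)$ is a supermartingale in $[0,1]$. With $\psi(z)=z(2-z)$ we have $(\Delta z)^2=\psi'(z)\Delta z-\Delta\psi(z)$, where $\psi'\ge0$ and $0\le\psi\le1$. So the expected sum of $(\Delta z)^2$ over all responses is at most $1$. Given $B$, the responses of this claim thus contribute at most $\delta\lambda(B)$ in expectation. All responses together contribute at most $\delta\cdot4\Omega\cdot3=12\,\delta\Omega$ to $\E[Q]$.
\end{itemize}

Hence $\E[Q]\le84L^{-3}$. By Markov's inequality, $Q\le L^{-5/2}$ with probability $1-o(1)$.

Now fix $i$, and let $M=g_i^{\rm lo}\cdot x$. This is a supermartingale with $|\Delta M|\le D$. By~(\ref{eq:start}), it starts at some $M_0\le g_i^{\rm lo}\cdot q$. For large $n$ we have $\Omega|\Delta M|\le2\Omega\delta\le\frac12$. As $\exp(z-z^2)\le1+z$ for $|z|\le\frac12$, the process
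$$\exp\Bigl(\Omega(M-M_0)-\Omega^2\sum(\Delta M)^2\Bigr)$$
is a supermartingale that starts at $1$, where the sum is over the steps so far. By Ville's inequality, with probability at least $1-n^{-2}$ we have $M-M_0\le\Omega Q+2L/\Omega$ at all times.

We take a union bound over the agents and combine it with the bound on $Q$. With probability $1-o(1)$, for all agents and at all times,
$$g_i^{\rm lo}\cdot(x-q)\le L^{-1/2}+\frac2L=o(1).$$
This completes the proof of Lemma~\ref{lem:concentration}. \hfill$\blacksquare$

\end{document}
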